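# Nonequilibrium Fluctuations for the Simple Exclusion Process with Colour

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the symmetric nearest neighbour simple exclusion process with coloured particles, started out of equilibrium in any dimension $d\ge2$. This system is of non-gradient type. We show that the finite dimensional distributions of the colour density fluctuations converge to those of a system of coupled generalized Ornstein–Uhlenbeck processes. More generally, we prove the central limit theorem for the empirical measure of the particle paths, and we identify its variance. No smallness assumption is made on the initial profile.

## 1. Introduction

In the symmetric simple exclusion process, particles move on the torus $\mathbb T_N=(\mathbb Z/N\mathbb Z)^d$, and each jumps at rate one to each empty neighbouring site. Give every particle one of $k$ colours, which it keeps forever. The colour-blind process is exactly solvable in many respects. The colour process is not: particles cannot exchange positions, and the current of a single colour is not a gradient.

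Throughout, $d\geq2$. Initially the sites are independent, and site $x$ holds a particle of colour $a$ with probability $\rho^a_0(x/N)$. The $\rho_0^a$ are smooth nonnegative functions on $\mathbb T^d$, and $\rho_0=\sum_a\rho^a_0$ takes values in $(0,1)$.

Under diffusive scaling the total density solves $\partial_t\rho=\Delta\rho$. Let $S(\rho)$ be the self diffusion coefficient, normalized so that an equilibrium tagged particle converges to the diffusion with generator $S(\rho)\Delta$. It is positive on $(0,1)$ [KV] and infinitely differentiable [LOV]. Put
$$b(\rho)=S'(\rho)-\frac{1-S(\rho)}{\rho},\qquad \mathcal A_t=S(\rho_t)\Delta+b(\rho_t)\nabla\rho_t\cdot\nabla .$$
Quastel [Q] showed that the colour densities follow $\partial_t\rho^a=\mathcal A_t^*\rho^a$. We study the fluctuations about this limit. If $\eta^a_t(x)$ indicates a particle of colour $a$ at $x$, let
$$Y^{a,N}_t(f)=N^{-d/2}\sum_x f(x/N)\big(\eta^a_{N^2t}(x)-E\eta^a_{N^2t}(x)\big).$$

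**Theorem 1.1.** *The variables $Y^{a,N}_t(f)$, for $t\ge0$, $1\le a\le k$ and smooth $f$, converge in finite dimensional distributions to the solution of*
$$\partial_tY^a=\mathcal A_t^*Y^a+\Delta\big(\rho^aS'(\rho)Y\big)-\nabla\cdot\big(\rho^a\nabla(b(\rho)Y)\big)+\nabla\cdot\Xi^a,\qquad Y=\sum_aY^a. \tag{1.1}$$
*The $d$ coordinates of $\Xi$ are independent space-time white noises with colour covariance matrix*
$$2S(\rho)\Big(\rho^a\delta_{aa'}-\frac{\rho^a\rho^{a'}}{\rho}\Big)+2(1-\rho)\frac{\rho^a\rho^{a'}}{\rho}.$$
*The initial field is an independent white noise with covariance $\rho_0^a\delta_{aa'}-\rho_0^a\rho_0^{a'}$.*

Jankowski [J] proved the corresponding theorem for the one-dimensional zero range process, which is a gradient system. She conjectured that for simple exclusion the fields $Y^a-(\rho^a/\rho)Y$ solve an autonomous equation, driven by a noise independent of that of $Y$. Equation (1.1) confirms this when the proportions $\rho^a/\rho$ are constant, with $\mathcal A_t^*$ as the drift operator. When the proportions vary, there are additional terms coupling these fields to $Y$.

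The question behind [J] concerns the empirical measure of the particle paths. For simple exclusion its law of large numbers, or propagation of chaos, is due to Rezakhanlou [R]. Its large deviations in $d\ge3$ are due to Quastel, Rezakhanlou and Varadhan [QRV]. The central limit theorem was left open in [J]. It is our main result, Theorem 2.1, and Theorem 1.1 is a special case.

Nonequilibrium fluctuations are known for colour-blind simple exclusion by duality [Ra]. Beyond such solvable cases, they were obtained by Chang and Yau [CY] for the one-dimensional Ginzburg–Landau model, by Jara and Menezes [JM] for weakly asymmetric exclusion in $d\le3$, and by Landim and Sethuraman [LS] for gradient exclusion processes in $d\le3$. The last paper lists both $d\ge4$ and non-gradient systems as open. For non-gradient systems, the literature contains equilibrium fluctuations [Lu] and quantitative hydrodynamic limits [FGW].

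The method of [JM, LS] requires a relative entropy of order $o(N^{d/2})$. We need only $N^{d-\alpha}$ for some $\alpha>0$, which is why the dimension plays no role. We study the effect on an observable of inserting one particle into a hole. This effect solves a closed equation, whose source is the difference between the expected futures of two neighbouring particles. A pointwise estimate on that difference then allows an energy estimate to close. The plan is inspired by sensitivity estimates and large-scale regularity in stochastic homogenization [AL, GO]. We also use the resolvent corrector of [KV], the degree estimates of [LOV], and entropy arguments in the spirit of [Y, K].

Two limitations should be stated. We prove convergence of finite dimensional distributions, and not tightness. Also, we centre at the exact mean. For $d\ge4$ the hydrodynamic profile is not an accurate enough centring even with one colour, and we do not prove that it is for $d=2,3$.

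Section 2 states the theorem for paths. Sections 3 and 4 contain notation and preliminary results. Section 5 proves the pointwise estimate, which involves only the colour-blind process and a tagged particle. Section 6 treats the colour process and completes the proof.

## 2. Fluctuations of Particle Path Empirical Measures

Particle $i$ has colour $a_i$, position $X_i(t)$ and rescaled path $\omega_i(t)=X_i(N^2t)/N$. Let $\Pi$ be the measure on pairs $(a,\omega)$ under which $(a,\omega(0))$ has density $\rho_0^a$ and $\omega$ is a diffusion with generator $\mathcal A_t$. The density of $\omega(t)$ is $\rho_t$. Propagation of chaos says that $N^{-d}\sum_i\delta_{(a_i,\omega_i)}\to\Pi$.

A *cylinder function* is $F(a,\omega)=f(a,\omega(t_0),\dots,\omega(t_n))$, with $f$ smooth and $0=t_0<\dots<t_n=T$. Set
$$\Gamma_N(F)=N^{-d/2}\Big(\sum_iF(a_i,\omega_i)-E\sum_iF(a_i,\omega_i)\Big).$$

For $t_j<t<t_{j+1}$, the $\Pi$-conditional expectation of $F$ given the colour and the past is a smooth function of $\omega(t_0),\dots,\omega(t_j),\omega(t)$. Let $Z_t$ and $H_t$ be its gradient and Laplacian in the last variable. Let $F_0=E_\Pi[F\mid a,\omega(0)]$. We write a bar, and $\operatorname{Var}_x$, for the mean and variance given that the position at the relevant time is $x$. Variances of vectors are summed over coordinates. Let $W$ solve
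$$(\partial_t+\Delta)W=b(\rho)\nabla\cdot(\rho\bar Z)-\rho S'(\rho)\bar H,\qquad W_T=0. \tag{2.1}$$

**Theorem 2.1.** *For every cylinder function $F$, $\Gamma_N(F)$ converges in law to a centred Gaussian variable with variance*
$$\begin{aligned}\sigma^2(F)={}&\int\Big[\rho_0\operatorname{Var}_x(F_0)+\rho_0(1-\rho_0)(\bar F_0+W_0)^2\Big]dx\\&+2\int_0^T\!\!\int\Big[\rho S(\rho)\operatorname{Var}_x(Z_t)+\rho(1-\rho)\,|\bar Z_t+\nabla W_t|^2\Big]dx\,dt .\end{aligned}\tag{2.2}$$

Since $\Gamma_N$ is linear, the convergence is joint for finitely many $F$. The function $W_t(x)$ is the effect, on all the other particles, of adding a particle at $(t,x)$.

*Proof of Theorem 1.1.* A linear combination of the $Y_t^{a,N}(f)$ is $\Gamma_N(F)$ with $F=\sum_jf_j(a,\omega(t_j))$. Let $v^a$ solve $(\partial_t+\mathcal A_t)v^a=0$ backwards, adding $f_j(a,\cdot)$ at time $t_j$. Then $Z_t=\nabla v^a_t(\omega(t))$. By (2.1) and the identity $S+\rho S'-\rho b=1$, the functions $\phi^a=v^a+W$ satisfy, between the $t_j$,
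$$(\partial_t+\mathcal A_t)\phi^a+\sum_{a'}\big[\rho^{a'}S'\Delta\phi^{a'}-b\nabla\cdot(\rho^{a'}\nabla\phi^{a'})\big]=0 .$$
This is the adjoint of (1.1). The same linear combination for the solution of (1.1) therefore equals
$$\sum_aY_0^a(\phi_0^a)-\sum_a\iint\nabla\phi^a\cdot\Xi^a,$$
and its variance is (2.2). ∎

## 3. Notation and Assumptions

### 3.1. Notation

From now on time is microscopic. We also use tori $\mathbb T_L$ with $N^\delta\le L\le N$ for some $\delta>0$. On $\mathbb T_L$, a macroscopic function $\varphi$ is evaluated at $(t/L^2,x/L)$, and $\dot\varphi,\nabla\varphi,\Delta\varphi$ are its macroscopic derivatives. We write $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$, $\tau_x$ for translations, and $e$ for the $2d$ unit vectors.

A quantity is *negligible* if it is smaller than every power of $1/N$. An event is *overwhelming* if its complement has negligible probability. We write $A\lesssim B$ for $A\le CB$. We write $A\prec B$ if, for each $\varepsilon>0$, $A\le N^\varepsilon B$ for large $N$.

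Exponents called $C$ depend only on $d$. The exponent $\alpha>0$ may change from line to line. It does not depend on the lower bound for $L$, and in a bound $\ell^{-\alpha}$ it does not depend on $\ell$.

### 3.2. The Model

A configuration $\sigma$ assigns to each site a colour or a hole, and $\eta$ denotes its occupation variables. A bond $b$ is *open* if at least one endpoint is a hole. Let $\sigma^b$ be $\sigma$ with the endpoints of $b$ swapped, and let $\nabla_bf=f(\sigma^b)-f(\sigma)$. The generator is $\mathcal L=\sum_b\nabla_b$. Sums over bonds are over open bonds unless stated otherwise. Let $e_b$ be the displacement of the particle that crosses $b$, and $0$ if there is none.

We construct the process from rate one Poisson clocks on the bonds. Swapping at *every* ring gives the stirring process, which produces the same $\eta_t$. Its paths are simple random walks.

Let $m_t$ be the law of $\sigma_t$. We may *mark* a site $y$, either a hole or (with one colour) a particle, and let the mark move with the swaps. We keep the symbol $\mathcal L$ for this process. The measure giving weight $m_t(\sigma)$ to each $(y,\sigma)$ solves its forward equation. Put
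$$\langle f\rangle_t=L^{-d}E\sum_yf(y,\sigma_t),\qquad \mathcal D_t(f)=\sum_b\langle(\nabla_bf)^2\rangle_t,\qquad [\![f]\!]^2=\sup_t\langle f^2\rangle_t+\int\mathcal D_t(f)\,dt .$$
Time intervals always have length $O(L^2)$. If $(\partial_t+\mathcal L)\mathfrak e=-g$ wherever $\mathfrak e\ne0$, then
$$\langle\mathfrak e^2\rangle_s+\int_s^t\mathcal D(\mathfrak e)=\langle\mathfrak e^2\rangle_t+2\int_s^t\langle\mathfrak eg\rangle. \tag{3.1}$$

A *flow* is a family $J_b(y,\sigma)$, indexed by open bonds, which changes sign under the swap across $b$. Let $\operatorname{div}J=\sum_bJ_b$, and define the *score*
$$\mathfrak s_b=2\,\frac{m_t(\sigma^b)-m_t(\sigma)}{m_t(\sigma^b)+m_t(\sigma)}\in[-2,2].$$
Pairing each state with its swap gives
$$\langle\mathfrak e\operatorname{div}J\rangle=-\tfrac12\sum_b\big\langle(1+\tfrac12\mathfrak s_b)J_b\nabla_b\mathfrak e\big\rangle-\tfrac12\sum_b\langle\mathfrak e\,\mathfrak s_bJ_b\rangle. \tag{3.2}$$
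Write $|J|_t^2=L^{-d}\sum_bEJ_b^2$ for unmarked flows. From $x\operatorname{artanh}x\ge x^2$ we get
$$-\frac d{dt}\sum_\sigma m_t\log m_t\ge\tfrac12L^d|\mathfrak s|_t^2,\qquad\text{and so}\qquad\int|\mathfrak s|^2_t\,dt\lesssim1. \tag{3.3}$$

### 3.3. Typical States

The only assumption is the product initial law of Section 1. Given the stirring, $\eta_t$ has a product law with marginals bounded away from $0$ and $1$. Hence filling one hole changes probabilities by a bounded factor.

Liggett's inequality [Li, Proposition VIII.1.7] gives $E\prod_{x\in A}\eta_t(x)\le\prod_{x\in A}E\eta_t(x)$ for product initial laws, and likewise for $1-\eta_t$. So Hoeffding's bound applies. A union bound over a fine time grid shows that, with overwhelming probability,
$$\Big|\sum_{x\in Q}(\eta_t(x)-\rho_t(x))\Big|\le|Q|^{1/2}(\log N)^{3/5}+|Q|/N \tag{3.4}$$
for all rectangles $Q$ and all $t\le N^3$. Put $r_0=\lceil(\log N)^{2/3}\rceil$. Under (3.4), all cubes of side at least $r_0$ have density bounded away from $0$ and $1$.

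A state $(t,\eta)$ is *typical* if, given $\eta_t=\eta$, the probability that (3.4) fails at some time from $t$ on is negligible. Estimates for typical states are uniform once a negligible bound for this probability is fixed. From a typical state, or from the initial law, the state at any stopping time is typical with overwhelming probability.

## 4. Preliminary Results

### 4.1. Moving Particles

The first lemma is a form of the moving particle arguments of [Q].

**Lemma 4.1.** *Fix a site $y$. Suppose two particles and two holes, none at $y$, lie within distance $r$ of each other. Then the two particles can be exchanged, with everything else restored, by at most $Cr$ swaps across open bonds that do not touch $y$.*

*Proof.* A hole can be moved along any path. To move the second particle one step, bring a hole to the target site, avoiding the two particles and $y$. After the first step this costs $O(1)$ swaps per step. In this way make the particles adjacent.

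Choose a unit square containing them but not $y$, and bring two holes to its other corners. At most four sites must be avoided, two of them adjacent, so detours are bounded. Exchange the particles in four jumps, and undo all the earlier swaps in reverse order. ∎

The number of words of at most $Cr_0$ swaps in a given cube of side $Cr_0$ is $N^{o(1)}$.

**Lemma 4.2.** *Take one colour, any initial law, and $t\ge1$. With overwhelming probability, $m_t(\eta_t)\le N^{o(1)}m_t(\pi\eta_t)$ for all such words $\pi$ in all such cubes.*

*Proof.* Fix a small constant $h$ so that the bonds ringing in $[t-h,t]$ form a subcritical percolation. Let $\mathcal C$ be the union of the clusters meeting the cube. The rings in $\mathcal C$ form a word, whose length $n$ is at most a fixed power of $\log N$ with overwhelming probability.

A given word has probability $h^n/n!$ times a factor depending only on $\mathcal C$. Appending $\pi$ leaves $\mathcal C$ unchanged, is injective, and reduces this probability by at most a factor $A=\exp(O(r_0\log\log N))=N^{o(1)}$. Thus $m_t(B)\le A\,m_t(\pi B)$ for every set $B$, up to a negligible error. For $B=\{\eta:2A\,m_t(\pi\eta)<m_t(\eta)\}$ this shows that $m_t(B)$ is negligible. Take a union bound over $\pi$. ∎

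A function of $\sigma$ in $\Lambda_r\setminus\{0\}$ is *centred* if it has mean zero under the uniform measure with any given colour counts. Functions that are odd under $x\mapsto-x$ are centred.

**Lemma 4.3.** *Let $r\ge N^\delta$, and let $g$ be centred with $|g|\le1$. Then $g=\operatorname{div}J+R$, where $J$ is a flow depending on $\sigma$ in $\Lambda_{2r}$ and supported on bonds of $\Lambda_{2r}$ not touching $0$. We have $|J_b|+|R|\lesssim r^C$, and for every homogeneous product measure $\nu$,*
$$\sum_bE_\nu J_b^2\prec r^2E_\nu g^2 .$$
*The remainder $R$ vanishes if there is one colour, or if every cube of side $r_0$ contains three holes.*

*Proof.* First allow all swaps in the punctured cube. The spectral gap is at least that of one random walk [CLR], so it is $\gtrsim r^{-2}$. The mixing time is then $\lesssim r^{d+2}$. Hence $g=\sum_{\text{all }b}\nabla_bg^\sharp$, with $|g^\sharp|\lesssim r^C$ and $\sum_{\text{all }b} E_\nu(\nabla_bg^\sharp)^2\lesssim r^2E_\nu g^2$.

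If $b$ joins particles of different colours and there are two holes within distance $Cr_0$, reroute the flow $\nabla_bg^\sharp$ along the path of Lemma 4.1. Use one path for each pair $\{\sigma,\sigma^b\}$. This preserves the divergence. Each transition is used $N^{o(1)}$ times, and $\nu$ is constant along the paths. The bonds that cannot be rerouted make up $R$. ∎

### 4.2. The Corrector

Consider a tagged particle on $\mathbb Z^d$, with environment $\eta$ on $\mathbb Z^d\setminus\{0\}$. Let $(\vartheta_e\eta)(x)=\eta(x+e)$ for $x\ne-e$, and $(\vartheta_e\eta)(-e)=\eta(e)$. Put
$$\mathsf T_ef=f\circ\vartheta_e-f,\qquad P_e=1-\eta(e),\qquad V=\sum_eeP_e .$$
The environment has generator $\mathcal L^{\rm tag}=\mathcal L_0+\sum_eP_e\mathsf T_e$, where $\mathcal L_0$ is stirring off the origin. Let $D_xf$ be the value of $f$ with $x$ occupied minus its value with $x$ empty.

For $\lambda=\ell^{-2}$, let $\chi=(\lambda-\mathcal L^{\rm tag})^{-1}V$. This is the mean displacement at an exponential time of rate $\lambda$. It does not depend on the density, it is odd, and $|\chi|\lesssim\ell^2$. By lattice symmetry, all matrices of expectations formed from it below are scalar. We use three further facts, with $\ell$ a positive power of $N$.

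**(a)** The drifts of all the particles sum to zero. Hence $\sum_z\eta(z)\chi(\tau_z\eta)=0$ for finite configurations.

**(b)** By finite speed of propagation, changing $\eta$ outside $\Lambda_{\ell^4}$ changes $\chi$ by $O(e^{-\ell/2})$. We therefore use $\chi$ as a local function on tori, and omit errors of this order.

**(c)** Under a Bernoulli measure, $D_x\chi$ is negligible in $L^2$ for $|x|\ge\ell N^\varepsilon$. Indeed, a discrepancy at $x$ follows a stirring path until it reaches the tagged particle. By reversibility, the particle's displacement is half the difference of a forward and a backward martingale with bounded jumps and rates. Both the path and the particle therefore move diffusively with overwhelming probability.

In the rest of this subsection, expectations, norms and inner products refer to the Bernoulli measure of density $\rho$. Bounds are uniform for $\rho$ in compact subsets of $(0,1)$. Define
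$$S_\lambda=1-\rho-E[V_1\chi_1],\qquad b_\lambda=\lambda\sum_yy_1E[D_y\chi_1].$$
Then $S_\lambda\to S$ as $\lambda\to0$ [KV]. Since $\vartheta_e$ preserves the measure,
$$\sum_ee_1E[P_e(e_1+\mathsf T_e\chi_1)]=2S_\lambda,\qquad\sum_ee_1E[\eta(e)(e_1+\mathsf T_e\chi_1)]=2(1-S_\lambda), \tag{4.1}$$
where $e_1$ is the first coordinate of $e$.

**Proposition 4.4.** *Let $\chi'$ be the corrector at a scale $\ell'\ge2\ell$. The following are all $O(\ell^{-\alpha})$:*
$$\lambda\|\chi\|^2,\qquad\lambda\sum_x\|D_x\chi\|^2,\qquad S_\lambda-S,\qquad b_\lambda-b,\qquad\lambda\sum_yE[(1-\eta(y))(D_y\chi_1)\chi_1'].$$

*Proof.* Write $\chi,V$ for the first coordinates. Expand functions in the orthonormal basis
$$\prod_{x\in A}\frac{\eta(x)-\rho}{\sqrt{\rho(1-\rho)}},\qquad A\subset\mathbb Z^d\setminus\{0\}\text{ finite},$$
and put $n=|A|$. The operator $\mathcal L_0$ acts by stirring $A$; call its Dirichlet form $\mathcal E_0$. The map $\vartheta_e$ shifts $A$ by $e$, except that $-e$ goes to $e$. The projection $P_e$ connects $A$ only with itself and with $A\triangle\{e\}$.

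For a positive weight $\mathsf w(A)$ of polynomial growth, put $g=\mathsf w\chi$. All sums below converge because $\chi$ is quasi-local. Testing the resolvent equation with $\mathsf w^2\chi$ gives
$$\lambda\|g\|^2+\mathcal E_0(\mathsf w^{-1}g,\mathsf wg)+\tfrac12\sum_e(P_e\mathsf T_e\mathsf w^{-1}g,\mathsf T_e\mathsf wg)=(V,\mathsf wg). \tag{4.2}$$
Our weights are even, and $V$ is a difference of two basis functions of degree one. So the right side is $\lesssim\mathcal E_0(g)^{1/2}$.

*Step 1: a Hardy inequality.* Let $\mathsf r(A)=K+\sum_{x\in A}|x|^2$. For a large constant $K$ and odd $g$,
$$\sum_A\frac n{\mathsf r}\,g(A)^2\lesssim\mathcal E_0(g). \tag{4.3}$$
For $n=1$, apply the Poincaré inequality on dyadic annuli, on which $g$ has mean zero. For $n\ge2$, we have $\mathcal L_0\mathsf r\ge2dn$, and the squared increments of $\mathsf r$ sum to at most $8\mathsf r+2dn$. Also $n/\mathsf r\to0$ uniformly as $K\to\infty$. Taylor's formula gives
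$$-\mathsf r^{1/2}\mathcal L_0\mathsf r^{-1/2}\ge\frac{2dn-6-o(1)}{2\mathsf r}\gtrsim\frac n{\mathsf r}.$$
The ground state inequality now yields (4.3).

*Step 2: a spatial weight.* Take $\mathsf w=\mathsf r^\beta$. Its squared relative increments under stirring sum to $O(\beta^2/\mathsf r)$. Its relative increment under a shift is $O(\beta\sqrt{n/\mathsf r})$. The matrix entries of $\mathsf wP_e\mathsf w^{-1}-P_e$ are $O(\beta/\mathsf r)$.

Since $P_e\geq0$ and $g(\emptyset)=0$, the left side of (4.2) is at least
$$\lambda\|g\|^2+\mathcal E_0(g)-O(\beta)\sum_A\frac n{\mathsf r}g^2 .$$
For small $\beta$, (4.3) gives $\sum_A(\lambda\mathsf r^{2\beta}+\mathsf r^{2\beta-1})\chi^2\lesssim1$. By Hölder's inequality, $\lambda\|\chi\|^2\lesssim\lambda^{2\beta}$.

Now $\partial_\lambda S_\lambda=\|\chi\|^2$, so $S_\lambda-S=O(\lambda^{2\beta})$. Using $\mathcal L^{\rm tag}(\chi-\chi')=\lambda\chi-\lambda'\chi'$ along dyadic scales, we also get $\mathcal E_0(\chi-\chi')\lesssim\lambda^{2\beta}$.

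*Step 3: a degree weight.* As in [LOV],
$$\|\mathsf T_ef\|^2\lesssim\mathcal E_0(\sqrt{n+1}\,f).$$
To see this, shift the points of $A$ one at a time in decreasing order of $x\cdot e$, using a fixed detour to transpose $\pm e$. This takes $n+O(1)$ swaps, and each transition is used by $O(1)$ sets.

Take $\mathsf w=n+K$, which commutes with $\mathcal L_0$ and $\mathsf T_e$. The symmetric part of $\mathsf wP_e\mathsf w^{-1}-P_e$ has entries $O((n+K)^{-2})$. So the third term in (4.2) is at least $-O(1/K)\,\mathcal E_0(g)$. For large $K$ we obtain $\lambda\|n\chi\|^2+\mathcal E_0(n\chi)\lesssim1$.

Interpolating with Step 2 gives $\lambda\sum_x\|D_x\chi\|^2\asymp\lambda\|\sqrt n\chi\|^2\lesssim\ell^{-\alpha}$, and
$$\|\mathsf T_e\chi\|\lesssim1,\qquad\|\mathsf T_e(\chi-\chi')\|\lesssim\ell^{-\alpha}. \tag{4.4}$$

*Step 4: inserting a particle.* Let $h_e=(e_1+\mathsf T_e\chi)(\eta+\delta_e)$ when $\eta(e)=0$. Let $\mathcal L_1$ generate the environment together with a marked hole $y$. Subtract the resolvent equations at $\eta+\delta_y$ and at $\eta$. The only unmatched move is the jump of the tagged particle into $y$, so
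$$(\mathcal L_1-\lambda)D_y\chi=\sum_e1_{\{y=e\}}h_e. \tag{4.5}$$
Put $\mathsf Z=\sum_y(1-\eta(y))D_y\chi$. Sum (4.5) over holes, and use $h_{-e}\circ\vartheta_e=-h_e$:
$$(\mathsf Z,(\lambda-\mathcal L^{\rm tag})f)=\tfrac12\sum_e(P_eh_e,\mathsf T_ef).$$
The choice $f=\lambda(\chi'-\chi)/(\lambda-\lambda')$ and (4.4) give $\lambda(\mathsf Z,\chi')=O(\ell^{-\alpha})$, which is the last claim. The choice $f=\chi$ shows that $(\mathsf Z,V)$ converges as $\ell\to\infty$, with error $O(\ell^{-\alpha})$.

Finally, the formula $\partial_\rho Ef=\sum_yED_yf$, applied to $f=V\chi$, gives
$$S_\lambda'=-\frac{1-S_\lambda}\rho-\frac{(\mathsf Z,V)}{1-\rho}.$$
Hence $S_\lambda'=S'+O(\ell^{-\alpha})$. Multiply (4.5) by $y_1$, sum over holes and take expectations. Reversibility, the identity $\mathcal L_1y_1=-V$ and (4.1) give
$$-(\mathsf Z,V)-(1-\rho)b_\lambda=\frac{2(1-\rho)(1-S_\lambda)}{\rho}.$$
Thus $b_\lambda=S_\lambda'-(1-S_\lambda)/\rho=b+O(\ell^{-\alpha})$. ∎

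Suppose the particles carry real colours $\xi$, with $\xi=0$ at holes. The formal sum
$$U^\chi=\sum_z\xi(z)\big(z+\chi(\tau_z\eta)\big)$$
has local gradients. Take a homogeneous product measure in which a particle's colour has mean $c$. Write $\xi=c\eta+(\xi-c\eta)$ and use (a). The tagged particle's corrected position has quadratic variation rate $2(S_\lambda-\lambda\|\chi_1\|^2)$ in each coordinate. So for vectors $p,\tilde p$, the mean per site of $\sum_b(p\cdot\nabla_bU^\chi+\tilde p\cdot e_b)^2$ is
$$2\rho S\operatorname{Var}(\xi)\,|p|^2+2\rho(1-\rho)|cp+\tilde p|^2+O(\ell^{-\alpha}), \tag{4.6}$$
where $\operatorname{Var}(\xi)$ is the variance of a particle's colour. The same calculation gives the bilinear version for two colourings.

### 4.3. Local Equilibrium Principle

We apply this subsection either to one colour on $\mathbb T_L$, or to several colours on $\mathbb T_N$. In the latter case (3.4) holds with overwhelming probability. The remainder $R$ of Lemma 4.3 is therefore always zero or negligible.

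Given a smooth profile of colour densities, let $\nu_{t,y}$ be the homogeneous product measure with its values at $(t,y)$. When $y$ is marked, we condition on its type. Fix $\delta_1=\delta_1(d)$ so small that $r=L^{\delta_1}$ satisfies $r^C\le L^{1/2}$ for the powers of $r$ arising in the next proof. We assume:

**(LE)** The empirical colour densities in $y+\Lambda_r$ differ from the profile at $(t,y)$ by $O(L^{-\alpha})$, in expectation and on average over $(t,y)$.

**Lemma 4.5.** *There is $\delta_0>0$ with the following property. Let $h=h(t,y,\tau_y\sigma)$ have range at most $L^{\delta_0}$, with $|h|\le1$. Let $\bar h(t,y)$ be its $\nu_{t,y}$-mean. Then for every $\mathfrak e$,*
$$L^{-2}\int|\langle\mathfrak e(h-\bar h)\rangle|\,dt\lesssim L^{-\alpha}[\![\mathfrak e]\!].$$

*Proof.* Consider the uniform average of $h$ given the colour counts in the punctured cube of radius $r$. Compare sampling with and without replacement. This shows that the average differs from $\bar h$ by at most $L^{C\delta_0}$ times the sum of $r^{-d}$ and the error in (LE).

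The rest of $h$ is centred. By Lemma 4.3, (3.2) and (3.3), it contributes at most
$$r^CL^{-2}\int\big(\mathcal D(\mathfrak e)^{1/2}+\langle\mathfrak e^2\rangle^{1/2}|\mathfrak s|\big)dt\lesssim r^CL^{-1}[\![\mathfrak e]\!].\qquad∎$$

For $\mathfrak e=1$ the same proof works without a mark. Apply that version to the absolute value of a block average. It follows that space-time averages of local functions with smooth coefficients obey the law of large numbers in $L^1$, at a polynomial rate, whenever their range and size are small enough powers of $L$.

Now take two colours $\xi=\pm1$, with total density $\rho$ and mean colour $c$, where $|c|\le1/2$. Assume
$$\dot\rho=\Delta\rho,\qquad\dot q=\mathcal A^*q=\nabla\cdot(\rho S\nabla c+c\nabla\rho),\qquad q=\rho c .$$
Let $\nu_t$ be the product measure with this profile, so that $\log\nu_t=\sum_x(\gamma\eta(x)+\beta\xi(x))+\text{const}$, with $\beta=\operatorname{artanh}c$. With $\chi'$ the corrector at scale $\ell'=L^{\delta'}$, put
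$$\Psi=\sum_x\big[\gamma\eta(x)+\beta\xi(x)+L^{-1}\xi(x)\nabla\beta\cdot\chi'(\tau_x\eta)\big].$$
By (a), on bonds within distance $O(\ell'^4)$ of $y$ we have $L\nabla_b\Psi=\nabla_b\tau_y\Psi_{t,y}+O(\ell'^C/L)$, where
$$\Psi_{t,y}=\frac{\nabla\rho}{\rho(1-\rho)}\cdot\sum_xx\,\eta(x)+\frac{\nabla c}{1-c^2}\cdot\sum_x(\xi(x)-c\eta(x))\big(x+\chi'(\tau_x\eta)\big)$$
and the coefficients are frozen at $(t,y)$. For one colour, omit all terms containing $c$ or $\xi$.

**Lemma 4.6.** *Assume (LE) on $[s,t]$. Assume also that at each time the expected densities, tested against smooth functions, follow the profile up to $O(L^{-\alpha})$. For small fixed $\delta'$, the relative entropy $H$ satisfies*
$$2L^{-d}H(m_t|\nu_t)+\int_s^t|\mathfrak s-\nabla\Psi|^2\le2L^{-d}H(m_s|\nu_s)+O(L^{-\alpha}).$$
*Here $\alpha$ depends on $\delta'$.*

*Proof.* Let $\mathfrak h_t$ be the integral over $\mathbb T^d$ of the negative single-site entropy of the profile, and let $I=\mathfrak h_s-\mathfrak h_t$. By (3.2),
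$$|\mathfrak s-\nabla\Psi|^2=|\mathfrak s|^2+4L^{-d}E\mathcal L\Psi+|\nabla\Psi|^2 .$$
We integrate the three terms, up to errors $O(L^{-\alpha})$.

By (3.3), the first is at most $2I+2L^{-d}(H(m_s|\nu_s)-H(m_t|\nu_t))$.

Since $E\mathcal L\Psi=\frac d{dt}E\Psi-E\partial_t\Psi$, the second is $4\iint(\gamma\dot\rho+\beta\dot q)=-4I$.

By Lemma 4.5 and (4.6), the third is
$$2\iint\Big(\frac{|\nabla\rho|^2}{\rho(1-\rho)}+\frac{\rho S|\nabla c|^2}{1-c^2}\Big)=2I,$$
where the equality follows from the equations for $\rho$ and $q$. The multiples of $I$ cancel. ∎

**Lemma 4.7.** *Assume (LE) and $\int|\mathfrak s-\nabla\Psi|\,dt\lesssim L^{1-\alpha}$, for a small fixed $\delta'$. Let $\ell=L^\delta$, with $\delta$ small enough. Let $g(\tau_y\sigma)$ be odd, with range $O(\ell^4)$ and size $O(\ell^C)$. Suppose that, for each $\nu=\nu_{t,y}$,*

- *$\|g\|_{L^2(\nu)}\lesssim\ell^{-1-\alpha}$, and*
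- *$g-E_\nu[g\mid\sigma\text{ in }\Lambda_{\ell N^\varepsilon}]$ is negligible in $L^2(\nu)$ for every $\varepsilon>0$.*

*Then for all $\mathfrak e$,*
$$\int\Big|\Big\langle\mathfrak e\big(L^{-1}g-L^{-2}E_{\nu_{t,y}}[g\Psi_{t,y}]\big)\Big\rangle\Big|\,dt\lesssim\ell^{-\alpha}[\![\mathfrak e]\!].$$

*Proof.* Apply Lemma 4.3 separately to the conditional expectation and to the remainder, both of which are odd. This gives $g=\operatorname{div}J+R$ with $\sum_bE_\nu J_b^2\lesssim\ell^{-\alpha}$. By Lemma 4.5, the time average of $\sum_b\langle J_b^2\rangle$ satisfies the same bound. So the first term in (3.2) contributes $O(\ell^{-\alpha})[\![\mathfrak e]\!]$.

In the second term, replace $\mathfrak s_b$ by $L^{-1}\nabla_b\Psi_{t,y}$, at a cost $\ell^CL^{-\alpha}[\![\mathfrak e]\!]$. Then apply Lemma 4.5. The resulting mean is $-\frac12\sum_bE_\nu[J_b\nabla_b\Psi_{t,y}]=E_\nu[g\Psi_{t,y}]$, up to a negligible error. ∎

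The test function $\mathfrak e$ is arbitrary, so we may multiply $g$ by a smooth coefficient depending on $(t,y)$.

## 5. A Gradient Estimate for the Colour-Blind Process

Fix smooth functions $f_1,\dots,f_n$. For an occupied site $z$, let $v(t,z,\eta)$ be the expectation of
$$\prod_{j:\,N^2t_j>t}f_j(\omega(t_j)),$$
where $\omega$ is the rescaled path of the particle at $z$, given $\eta_t=\eta$. Let $\bar v(t,z)$ be the same expectation for the limiting diffusion.

**Theorem 5.1.** *Let $(t,\eta)$ be typical, and let $z,z'$ be occupied with $|z-z'|\le Cr_0$. Then $|v(t,z',\eta)-v(t,z,\eta)|\prec1/N$. Moreover, there are $\theta,\alpha>0$ such that, if $(t,t+N^{2-2\theta}]$ contains no $N^2t_j$, and $\ell=N^\delta$ with $\delta$ small, then*
$$N\big(v(t,z',\eta)-v(t,z,\eta)\big)=\nabla\bar v(t,z)\cdot\big(z'-z+\chi(\tau_{z'}\eta)-\chi(\tau_z\eta)\big)+O(\ell^{-\alpha}).$$

### 5.1. Outline of Proof

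We first homogenize the particles on average. An entropy argument then shows that the law of one particle, given the unlabelled configuration, is spread out. This converts the averaged estimate into one for each particle. Iterating over scales, two neighbouring particles become indistinguishable at the almost optimal rate $t^{-1/2}$.

### 5.2. An Averaged Estimate

**Proposition 5.2.** *Let $\rho$ be either a constant in a compact subset of $(0,1)$, or the hydrodynamic profile from some time on. Start the process on $\mathbb T_L$ from a configuration whose averages over cubes of side $\lceil L^{1/2}\rceil$ are within $O(L^{-\kappa})$ of those of $\rho_0$. Let $\dot\varphi+\mathcal A\varphi=0$ on a bounded time interval. Let $T_i$ be the end of that interval, or the exit time of particle $i$ from a given set if that is earlier. Then for all real $u_i$,*
$$E\Big(\sum_iu_i\big[\varphi(T_i,X_i(T_i))-\varphi(0,X_i(0))\big]\Big)^2\lesssim L^{d-\alpha}\sup_t\|\varphi_t\|_{C^6}^2\sum_iu_i^2,$$
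*where $\alpha$ depends only on $\kappa$ and $d$.*

*Proof.* The mean $E\eta_t$ solves the discrete heat equation, and the occupation variables are negatively correlated. So for $t\ge L^{3/2}$, the density in a cube of side $r\le L^{1/2}$ is within $O(r^{-d/2}+L^{-\kappa}+L^{-1/4})$ of $\rho$ in $L^2$. This gives (LE), and the hypotheses of Lemma 4.6 after time $L^{3/2}$.

By (3.3), there is $s\in[L^{3/2},2L^{3/2}]$ with $|\mathfrak s|_s^2\lesssim L^{-3/2}$. Cut the torus into blocks of side about $r$, a small power of $L$, and make $\nu_s$ constant on blocks. This changes the relative entropy by $O(rL^{d-1})$.

In a block with a given particle count, the logarithmic Sobolev constant is at most a constant times the inverse gap times the logarithm of the number of states [DS]. It is thus $O(r^C)$, and it tensorizes over blocks. So the relative entropy conditional on the counts is $O(r^CL^{d-3/2})$. By Stirling's formula, the relative entropy of the counts is at most a constant times
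$$\sum_{\rm blocks}\big(r^dE|\text{density}-\rho|^2+\log r\big).$$
Hence $H(m_s|\nu_s)\lesssim L^{d-\alpha}$. Lemma 4.6 after time $s$, and (3.3) before it, give $\int|\mathfrak s-\nabla\Psi|\,dt\lesssim L^{1-\alpha}$.

Normalize $\varphi$ to have norm one. Mark a particle $z$ and put $\psi=\varphi+L^{-1}\nabla\varphi\cdot\chi(\tau_z\eta)$, with $\ell$ a small power of $L$. Then $g=(\partial_t+\mathcal L)\psi$ equals
$$L^{-1}\nabla\varphi\cdot\lambda\chi+L^{-2}\Big[\dot\varphi+\sum_eP_e\Big(\tfrac12(e\cdot\nabla)^2\varphi+(e\cdot\nabla)\nabla\varphi\cdot\chi\circ\vartheta_e\Big)\Big]+O(\ell^CL^{-3}).$$
Lemma 4.7 applies to $\lambda\chi$, by Proposition 4.4, fact (c) and the Efron–Stein inequality. It replaces the first term by $L^{-2}b_\lambda\nabla\rho\cdot\nabla\varphi$. Lemma 4.5 replaces the bracket by $\dot\varphi+S_\lambda\Delta\varphi$. The equation for $\varphi$ then gives
$$\int|\langle\mathfrak eg\rangle|\,dt\lesssim\ell^{-\alpha}[\![\mathfrak e]\!]\qquad\text{for all }\mathfrak e.$$

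Take $\mathfrak e$ to be the conditional expectation of the remaining integral of $g$, up to the stopping time. By (3.1), $[\![\mathfrak e]\!]\lesssim\ell^{-\alpha}$. The martingale decomposition of that integral gives
$$\sum_iE\Big(\int_0^{T_i}g\,dt\Big)^2\le L^d[\![\mathfrak e]\!]^2\lesssim L^d\ell^{-2\alpha}.$$

It remains to treat the Dynkin martingales $M_i$ of $\psi$. A swap changes $\psi$ for at most $O(\ell^C)$ particles, each by $O(\ell^C/L)$. Therefore $E(\sum u_iM_i)^2\lesssim\ell^C\sum u_i^2$. Since $|\psi-\varphi|\lesssim\ell^C/L$, the Cauchy–Schwarz inequality finishes the proof. ∎

By (3.4), the proposition applies with $L=N$ to typical states. Apply it on successive intervals between the $N^2t_j$, absorbing earlier factors into the $u_i$. Taking expectations and using duality in $u$, we get for typical $(t,\eta)$
$$\sum_z\eta(z)\,\big(v(t,z,\eta)-\bar v(t,z)\big)^2\lesssim N^{d-\alpha}. \tag{5.1}$$

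The proposition also has a *local form*. Fix $\theta>0$, on which $\alpha$ may now depend. Let $N^\delta\le L\le N^{1-\theta/4}$, and consider a time interval of length at most $L^2N^{-\varepsilon}$. Glue the cube of side $L$ centred at $x$ into a torus, and use the same clocks in its interior.

With overwhelming probability, no stirring path joins the boundary to $x+\Lambda_{L/3}$. So particles have the same trajectories in both systems until they leave $x+\Lambda_{L/4}$. By (3.4), a typical configuration on this torus satisfies the hypothesis with the constant profile $\rho_t(x)$. Hence Proposition 5.2 holds for the true process, for particles in $x+\Lambda_{L/4}$ stopped on leaving it, with $\mathcal A=S(\rho_t(x))\Delta$.

### 5.3. Smoothing and Localization

Start from a typical state, call the starting time $0$, and tag the particle at $z$. Let
$$p_t(x)=p_t^z(x,\eta)=P(X_t=x\mid\eta_t=\eta).$$
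Fix a smooth even compactly supported $K\ge0$ with $K\ge1$ on the unit ball. Put $K_r=r^{-d}K(\cdot/r)$ and
$$\hat K_rp=\eta\,\frac{K_r*p}{K_r*\eta}.$$
Under (3.4) we have $K_r*\eta\asymp1$, and so $\hat K_rp\lesssim r^{-d}$. We set $\hat K_rp=0$ when (3.4) fails. Norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are over $x$.

**Lemma 5.3.** *For $N^\delta\le r\le N^{1-\delta}$ and $t\lesssim N^2$, we have $\int_1^t\big(E\|p_s-\hat K_rp_s\|_1\big)^2ds\prec r^2$.*

*Proof.* Both $m_tp_t$ and $m_t$ solve the marked forward equation. Their relative entropy $E\sum_xp_t\log p_t$ lies in $[-d\log N,0]$. It decreases at rate at least
$$I_t=E\sum_{x,b}(\nabla_b\sqrt{p_t})^2,$$
so $\int I_t\,dt\le d\log N$.

For occupied $x,x'$ within distance $Cr_0$, Lemma 4.1 gives a path from $(x,\eta)$ to $(x',\eta)$. Lemma 4.2 compares the weights along it, and each transition is used $N^{o(1)}$ times. Up to negligible errors, and summing over occupied sites,
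$$E\sum_{|x-x'|\le Cr_0}\big(\sqrt{p_t(x)}-\sqrt{p_t(x')}\big)^2\prec I_t .$$
Join more distant pairs by lattice paths, replacing each site of the path by a nearest occupied site. This gives
$$E\sum_{x,x'}K_r(x-x')\big(\sqrt{p_t(x)}-\sqrt{p_t(x')}\big)^2\prec r^2I_t .$$
By Cauchy–Schwarz, $E\|p_t-\hat K_rp_t\|_1\prec r\sqrt{I_t}$, up to a negligible error. ∎

**Lemma 5.4.** *For $1\le t\le N^{2-\theta}$ and every $\varepsilon>0$, $\sup_{s\le t}|X_s-z|\le N^\varepsilon\sqrt t$ with overwhelming probability.*

*Proof.* Let $a\le1$ be the infimum of the exponents $a'$ such that, for every $\delta>0$, the displacement is at most $t^{a'}$ with overwhelming probability, uniformly over typical states and $N^\delta\le t\le N^{2-\theta}$. It suffices to show $a\le1/2$. Suppose $a>1/2$. Take $\varepsilon\ll\kappa$ small, and put $s=t^{1-2\kappa}$ and $L=s^{1/2+\varepsilon}$.

Use the local form of Proposition 5.2 for a time $s$. Take terminal data in $[0,1]$, equal to $0$ on $\Lambda_{L/8}$ and to $1$ off $\Lambda_{L/5}$. The solution $\varphi$ is nonnegative, negligible on $\Lambda_{L/10}$, and at least $1/2$ off $\Lambda_{L/4}$. So from a typical state, in any translate of $\Lambda_{L/10}$, the expected number of particles that move more than $CL$ in time $s$ is $O(L^{d-\alpha})$.

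Cut $[0,t]$ into windows of length $s$, with a uniform random offset. Call a window bad if the tagged particle moves more than $CL$ during it. By Lemma 5.3 with $r=L$, the expected number of bad windows is
$$\prec1+t^{2\kappa}\big(L/\sqrt t+L^{-\alpha}\big)\lesssim t^{\kappa+\varepsilon}.$$
In every window the displacement is at most $s^{a+\varepsilon}$, with overwhelming probability. Hence, with probability at least $1/2$, the maximal displacement is
$$\prec t^{1/2+\kappa+\varepsilon}+t^{a-\kappa(2a-1)+2\varepsilon}.$$
Both exponents are smaller than $a$. The strong Markov property at $(\log N)^2$ successive exit times makes the probability overwhelming, at the cost of a factor $(\log N)^2$. This contradicts the definition of $a$. ∎

**Lemma 5.5.** *Let $N^\delta\le R\le N^{1-\theta}$. From a typical state, for particles with $|z-z'|\le R$,*
$$E\|p^z_{R^2}-p^{z'}_{R^2}\|_1\prec\frac{|z-z'|}R+R^{-\alpha},\qquad|EX_{R^2}-z|\lesssim R^{1-\alpha}.$$
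*Also, $|v-\bar v|\lesssim N^{-\alpha_0}$ at typical states, where $\alpha_0>0$ depends only on $d$.*

*Proof.* Take $\kappa$ small. By Lemma 5.3, choose $s\in[\frac12R^{2-2\kappa},R^{2-2\kappa}]$ at which both $p_s^z$ and $p_s^{z'}$ are within $\prec R^{-\kappa}$ of their smoothings at scale $R^{1-2\kappa}$, in expected $\ell^1$ norm. Restrict these smoothings to balls of radius $R^{1-\kappa/2}$ about $z$ and $z'$, and call the results $\tilde p^z$ and $\tilde p^{z'}$. By Lemma 5.4 the loss is negligible. We have $\|\tilde p\|_2\lesssim R^{-d/2+C\kappa}$.

Let $X^y$ be the path of the particle at $y$ at time $s$. Use the local form of Proposition 5.2 with $L=R^{1+\kappa}$ and $u=\tilde p$. By Lemma 5.4 the stopping can be ignored. For $s\le t\le R^2$, and $f$ of $C^6$ norm $O(R^{C\kappa})$ at scale $L$, we get
$$E\Big|\sum_y\tilde p(y)\big[f(X^y_t)-P^S_{t-s}f(y)\big]\Big|\lesssim R^{C\kappa-\alpha}, \tag{5.2}$$
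where $P^S$ is the heat semigroup with the local constant diffusivity. Take $f(x)=(x-z)/L$ on $z+\Lambda_{L/4}$, and $t=R^2$. With Lemma 5.4 this proves the second claim.

For the first claim, put $r=R^{1-\kappa}$. Choose $t\in[\frac12R^2,R^2]$ at which both laws are within $\prec R^{-\kappa}$ of their smoothings at scale $r$. It suffices to bound $E\|K_r*(p_t^z-p_t^{z'})\|_1$, because the distance between the two laws is nonincreasing in time. By the Markov property,
$$K_r*p_t(x)=E\Big[\sum_yp_s(y)K_r(x-X_t^y)\,\Big|\,\eta_t\Big].$$
Replace $p_s$ by $\tilde p$. Apply (5.2) to $f=R^dK_r(x-\cdot)$ for $|x-z|\le R^{1+\kappa/2}$; other $x$ contribute negligibly. Up to errors $\prec R^{-\kappa}+R^{C\kappa-\alpha}$, we are left with
$$E\|P^S_{t-s}K_r*(\tilde p^z-\tilde p^{z'})\|_1\prec R^{-\kappa}+\big(|z-z'|+R^{1-\kappa/2}\big)/R .$$

For the last claim, run the process for a time $s\asymp N^{2-2\kappa}$ and smooth at scale $N^{1-2\kappa}$, as above. Then use (5.1) and Cauchy–Schwarz. Lemma 5.4 controls the change in $\bar v$, and in any factor $f_j$ met during this time. The total error is $\prec N^{-\kappa}+N^{C\kappa-\alpha}$. ∎

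### 5.4. Conclusion

*Proof of Theorem 5.1.* Fix $\theta<\alpha_0$ and put $t_*=N^{2-2\theta}$. Let $u_s=p_s^{z'}-p_s^z$, where $s$ is the time elapsed since $t$.

The signed measure $u_s$ has mass zero. Up to negligible errors, it lives within distance $\prec\sqrt s$ of $z$, for $s\ge1$. It is therefore $\frac12\|u_s\|_1$ times a mixture of measures $\delta_{y'}-\delta_y$ with $|y-y'|\prec\sqrt s$. By the Markov property and Lemma 5.5, for $N^\delta\le s\le t_*$,
$$E\|u_s\|_1\prec s^{-\alpha/2}\,E\|u_{s^{1-\alpha}}\|_1+\text{a negligible term}.$$
After boundedly many iterations we reach a time below $N^\delta$. As $\delta$ is arbitrary,
$$E\|u_s\|_1\prec(1+s)^{-1/2}\qquad(s\le t_*). \tag{5.3}$$

Let $\mu(s)=E[X_s^{z'}-X_s^z]$. For $s\le s'\le2s$, the difference $\mu(s')-\mu(s)$ is the expected pairing of $u_s$ with the mean displacement over time $s'-s$. So (5.3) and Lemmas 5.4 and 5.5 give $|\mu(s')-\mu(s)|\prec(1+s)^{-\alpha}$. Summing over dyadic times, we find that $|\mu|\prec1$ and that $|\mu(t_*)-\mu(s)|\prec(1+s)^{-\alpha}$. Averaging over an exponential time of rate $\lambda$ gives
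$$z'-z+\chi(\tau_{z'}\eta)-\chi(\tau_z\eta)=\mu(t_*)+O(\ell^{-\alpha}).$$

Suppose no $N^2t_j$ lies in $(t,t+t_*]$. Then
$$v(t,z',\eta)-v(t,z,\eta)=E\sum_yu_{t_*}(y)\,v(t+t_*,y,\eta_{t+t_*}).$$
Replace $v$ by $\bar v$ using Lemma 5.5, and expand $\bar v$ about $(t,z)$. By (5.3), the result is $N^{-1}\nabla\bar v(t,z)\cdot\mu(t_*)$, with an error $\prec N^{-1}(N^{\theta-\alpha_0}+N^{-\theta})$. This proves both claims in this case.

Otherwise, use the same identity up to time $N^2t_j$, with $f_jv$ in place of $v$. At that time the case just proved applies. Chaining through occupied sites shows that $f_jv$ has Lipschitz constant $\prec1/N$. Now use (5.3) and Lemma 5.4. ∎

## 6. Colour Density Fluctuations

We first prove Theorem 2.1 for linear combinations of products
$$F=f_0(a,\omega(0))\prod_{j=1}^nf_j(\omega(t_j)),\qquad|f_j|\le1/2.$$
Let $G_i(t)$ be the product of those factors for particle $i$ with $N^2t_j\le t$. Then
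$$M_t=N^{-d/2}\sum_iG_i(t)\,v(t,X_i(t),\eta_t)$$
is a martingale, and $\Gamma_N(F)=M_{TN^2}-EM_0$.

Given the original colours and all the paths, draw an independent sign for each particle and each factor, with mean equal to that factor. Let $\xi_i(t)$ be the product of the signs drawn up to time $t$. Its conditional mean is $G_i(t)$. Between the times $N^2t_j$, the signs form a two-colour exclusion process, which we call $\sigma_t$.

Let $c_t(x)$ be the $\Pi$-conditional mean of $G(t)$ given position $x$. Then $|c|\le1/2$, and $q=\rho c$ solves $\dot q=\mathcal A^*q$ between the $t_j$. Since $\bar Z=c\nabla\bar v$ and $\bar H=c\Delta\bar v$, equation (2.1) becomes
$$\dot W+\Delta W=b\nabla q\cdot\nabla\bar v-(1-S)c\Delta\bar v. \tag{6.1}$$

### 6.1. Local Equilibrium

Apply Proposition 5.2 on successive intervals, and use the independence of the signs and of the initial sites. This gives, for smooth $\varphi$,
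$$E\Big|N^{-d}\sum_x\xi_t(x)\varphi(x)-\int q_t\varphi\Big|\lesssim N^{-\alpha}\|\varphi\|_{C^8}. \tag{6.2}$$

We next verify (LE). Let $g_r$ be the Gaussian kernel of variance $r^2$. Take $\theta$ small, and then $\kappa$ small. For $N^\delta\le r\le N^{1-\theta}$, use the local form of Proposition 5.2 with $L=r^{1+2\kappa}$ and $s=r^{2+2\kappa}$. Together with Lemma 5.4 it gives
$$E\big|g_r*\xi_t(x)-g_{r'}*\xi_{t-s}(x)\big|\lesssim r^{C\kappa-\alpha},\qquad r'^2=r^2+2Ss\asymp r^{2+2\kappa},$$
provided no signs are drawn in between.

After boundedly many steps the scale lies between $N^{1-\theta}$ and $N^{1-\theta/2}$, and (6.2) applies. Only times within $O(N^{2-\theta})$ of some $N^2t_j$ are excluded. An average over a cube of side $r$ is, up to $O(r^{-1/3})$, a mixture of averages against translates of $g_{\sqrt r}$. With (3.4), this proves (LE).

The same holds for the four-colour process $(\xi,\xi')$ formed from two products with conditionally independent signs. Indeed, $\xi\xi'$ is again a sign process of this kind.

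Initially $m_0=\nu_0$. Drawing new signs maps the product measure $\nu_{t-}$ to $\nu_t$, so it does not increase relative entropy. Lemma 4.6, applied on each interval, therefore gives
$$\int|\mathfrak s-\nabla\Psi|\,dt\lesssim N^{1-\alpha}.$$
Thus Lemma 4.7 is available for the sign process, with a marked hole. We now fix $\ell=N^\delta$ with $\delta$ small enough.

### 6.2. Identifying the Jumps

For real colours put $U(t,\sigma)=\sum_z\xi(z)v(t,z,\eta)$. The jumps of $M$ are $N^{-d/2}\nabla_bU$, evaluated with the colours $G_i$. For a hole $y$, write $\eta^+=\eta+\delta_y$ and define
$$\mathcal W(t,y,\sigma)=\sum_z\xi(z)\big[v(t,z,\eta^+)-v(t,z,\eta)\big].$$
This is the change in $U$ caused by inserting a particle of colour zero at $y$. The next proposition takes the place of the Boltzmann–Gibbs principle.

**Proposition 6.1.** *Let $j_b=\nabla\bar v\cdot\nabla_bU^\chi+\nabla W\cdot e_b$, with the coefficients evaluated at $b$. For the sign process,*
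$$N^{-d}\int_0^{TN^2}\sum_bE\big(\nabla_bU-N^{-1}j_b\big)^2dt\to0,\qquad\big\langle(\mathcal W-W)^2\big\rangle_0\to0.$$

*Proof. Step 1: the equation for $\mathcal W$.* Mark the hole $y$. For $b=\{x,y\}$ with $x$ occupied, let
$$\Theta_b=\xi(x)\big[v(t,y,\eta^+)-v(t,x,\eta^+)\big],$$
and let $\Theta_b=0$ on all other bonds. This is a flow.

The function $U$ solves the backward equation, also in the presence of the inserted particle. The marked hole moves exactly as that particle does, except that it can swap with a neighbouring particle. Such a swap changes $U+\mathcal W$ by $\Theta_b$. Hence
$$(\partial_t+\mathcal L)\mathcal W=\operatorname{div}\Theta,\qquad\nabla_bU=\Theta_b-\nabla_b\mathcal W\quad\text{for }b=\{x,y\}. \tag{6.3}$$

Define $w$ and $\Theta^\chi$ as $\mathcal W$ and $\Theta$ were defined, with $z+\chi(\tau_z\eta)$ in place of $v$. Since $\mathcal L(z+\chi)=\lambda\chi$, the same argument gives
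$$\mathcal Lw-\operatorname{div}\Theta^\chi=\lambda w,\qquad\nabla_bU^\chi=\Theta^\chi_b-\nabla_bw. \tag{6.4}$$

Let $\tilde\Theta_b=N^{-1}\nabla\bar v\cdot\Theta_b^\chi$, with $\nabla\bar v$ evaluated at the midpoint of $b$, and put
$$\mathfrak e=\mathcal W-W-N^{-1}\nabla\bar v\cdot w .$$
The marked hole is a simple random walk. So by (6.3) and (6.4),
$$(\partial_t+\mathcal L)\mathfrak e=\operatorname{div}(\Theta-\tilde\Theta)-N^{-1}\nabla\bar v\cdot\lambda w-N^{-2}(h+\dot W+\Delta W)+O(\ell^CN^{-3}), \tag{6.5}$$
where, with $b_e=\{y,y+e\}$,
$$h=\sum_e(e\cdot\nabla)\nabla\bar v\cdot\Big(w(y+e,\sigma^{b_e})-\tfrac12\Theta^\chi_{b_e}\Big).$$

*Step 2: the divergence term.* By Section 3.3, $(t,\eta_t^+)$ is typical with overwhelming probability. On this event Theorem 5.1 gives $|\Theta-\tilde\Theta|\lesssim\ell^{-\alpha}/N$, except during a total time $O(N^{2-2\theta})$. During that time the bound is $\ell^C/N$. Only $2d$ bonds contribute. By (3.2) and (3.3),
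$$\int|\langle\mathfrak e\operatorname{div}(\Theta-\tilde\Theta)\rangle|\,dt\lesssim\ell^{-\alpha}[\![\mathfrak e]\!].$$
This is where the pointwise nature of Theorem 5.1 is needed. It lets us estimate the product of $\mathfrak e$, the score and the flow using only $L^2$ bounds on the first two.

*Step 3: the local terms.* Place the marked hole at the origin and write $\tilde\xi=\xi-c\eta$. By fact (a),
$$w=-c\chi(\eta)+\sum_z\tilde\xi(z)(D_{-z}\chi)(\tau_z\eta).$$
Under $\nu=\nu_{t,y}$, the $\tilde\xi(z)$ are independent and centred given $\eta$, with variance $(1-c^2)\eta(z)$. Proposition 4.4 therefore gives $\lambda E_\nu|w|^2\lesssim\ell^{-\alpha}$. The function $w$ is odd, and fact (c) gives the required locality. So Lemma 4.7 applies to $\lambda w$.

To compute the mean in that lemma, view the second sum from the particle at $z$, with the hole at $x=-z$:
$$\begin{aligned}\lambda E_\nu[w\Psi_{t,y}]&=-cb_\lambda\nabla\rho+\rho\lambda\sum_xE\big[(D_x\chi_1)(-x_1+\chi_1')\mid\eta(x)=0\big]\,\nabla c\\&=-b\nabla q+O(\ell^{-\alpha}).\end{aligned}$$
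The last equality uses the last two claims of Proposition 4.4.

In $h$, the terms containing $w$ have mean zero by oddness. Also $E_\nu\Theta^\chi_{b_e}=-cE[\eta(e)(e+\mathsf T_e\chi)]$. By (4.1),
$$E_\nu h=c(1-S_\lambda)\Delta\bar v .$$
By (6.1), these two means cancel $\dot W+\Delta W$ up to $O(\ell^{-\alpha})$. Lemmas 4.5 and 4.7 now show that the local terms of (6.5), paired with $\mathfrak e$, also contribute $O(\ell^{-\alpha})[\![\mathfrak e]\!]$.

*Step 4: the energy estimate.* On each interval between the times $N^2t_j$, (3.1) and Steps 2 and 3 give
$$[\![\mathfrak e]\!]^2\lesssim\langle\mathfrak e^2\rangle_{\rm right\ end}+\ell^{-\alpha}[\![\mathfrak e]\!].$$
Just before $N^2t_j$, the function $\mathcal W$ is the average, over the new signs, of its value at $N^2t_j$. The function $W$ is continuous, and $N^{-1}w=O(\ell^C/N)$. By Jensen's inequality, passing backwards through $N^2t_j$ increases $\langle\mathfrak e^2\rangle^{1/2}$ by at most $O(\ell^C/N)$. At the final time $\mathcal W=W=0$. Hence $[\![\mathfrak e]\!]\to0$ on the whole interval, which proves the second claim.

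Finally, let a particle jump across $b$ into the marked hole. The hole moves by $-e_b$, so (6.3) and (6.4) give
$$\nabla_bU-N^{-1}j_b=\Theta_b-\tilde\Theta_b-\nabla_b\mathfrak e+O(\ell^CN^{-2}).$$
Each such jump is counted once when we sum over holes. The first claim follows. ∎

### 6.3. Quadratic Variation

The expressions in Proposition 6.1 are affine in the colours. By Jensen's inequality, the proposition remains true when the signs $\xi_i$ are replaced by their conditional means $G_i$.

Let $\tilde M$ be the compensated sum of the jumps $N^{-1-d/2}j_b$, computed with the $G_i$. Then
$$E\big(M_{TN^2}-M_0-\tilde M_{TN^2}\big)^2\to0,$$
and the jumps of $\tilde M$ tend to zero uniformly.

Take two products $F$ and $F'$, possibly equal, with conditionally independent signs. The predictable covariation of $\tilde M$ and $\tilde M'$ is the conditional expectation, given the paths and original colours, of
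$$N^{-d-2}\int_0^{TN^2}\sum_bj_b(\xi)\,j_b'(\xi')\,dt .$$
This is a space-time average of local functions of the four-colour process. By Section 6.1, Lemma 4.5 and (4.6), it converges in $L^1$ to
$$2\iint\Big[\rho S\operatorname{Cov}_x(G,G')\,\nabla\bar v\cdot\nabla\bar v'+\rho(1-\rho)(c\nabla\bar v+\nabla W)\cdot(c'\nabla\bar v'+\nabla W')\Big]dx\,dt .$$
Since $Z=G\nabla\bar v$, this is the bilinear form of the second line of (2.2).

A martingale whose jumps vanish uniformly, and whose predictable variation converges in probability to a deterministic function, converges to a Gaussian martingale, stably with respect to the initial $\sigma$-field [JS, Chapter VIII]. So for any linear combination of products, $M_{TN^2}-M_0$ is asymptotically Gaussian and independent of the initial configuration. Its limiting variance is the second line of (2.2).

### 6.4. Conclusion

Let $a_z$ be the colour initially at $z$, and put
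$$\tilde M_0=N^{-d/2}\sum_z\eta_0(z)\big[f_0(a_z,z)\bar v(0,z)+W_0(z)\big].$$
Inserting a particle of colour $a$ into a hole $y$ changes $N^{d/2}(M_0-\tilde M_0)$ by
$$f_0(a,y)\big[v(0,y,\eta_0^+)-\bar v(0,y)\big]+\mathcal W(0,y)-W_0(y).$$
By (5.1) and Proposition 6.1, this tends to zero in mean square, on average over $y$. The initial sites are independent, so the Efron–Stein inequality gives $\operatorname{Var}(M_0-\tilde M_0)\to0$.

Now $\tilde M_0$ is a normalized sum of bounded independent variables. After centring it is asymptotically Gaussian, with variance the first line of (2.2). This proves Theorem 2.1 for linear combinations of products.

The proof also shows that $\sup_NE\Gamma_N(F)^2<\infty$ for every product. By the uniform boundedness principle for multilinear maps on Fréchet spaces, there is an integer $p$ such that
$$\sup_N\|\Gamma_N(F)\|_{L^2}\lesssim\prod_j\|f_j\|_{C^p}.$$
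A general cylinder function has a rapidly convergent Fourier expansion in products, and $\sigma^2$ is continuous in the smooth topology. Truncating the expansion completes the proof of Theorem 2.1. ∎
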